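\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{f}}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSO}{\mathrm{GSO}}
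\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ebf}{\mathbf{e}}

\begin{document}
\title{Abel--Jacobi Invariants of Geodesics on Bianchi Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integrals of a base change harmonic $2$-form on a Bianchi manifold over surfaces bounded by special geodesics. Under a Heegner hypothesis, we show that each of them is a quotient of two regulator integrals on modular curves, and hence a quotient of periods. This extends the relation between Bianchi periods and $K_1$ from closed surfaces to surfaces with boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

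The Abel--Jacobi map attaches a number to a cycle homologous to zero, by integrating a harmonic form over a chain that the cycle bounds. On a modular curve, it sends Heegner divisors to elliptic logarithms of algebraic points. Darmon and Logan \cite{DL03} conjectured that the same happens for certain non-algebraic cycles on Hilbert modular surfaces, and there are variants of this conjecture over arbitrary number fields \cite{Tr06, GMS15}. In all of them, the Abel--Jacobi map is taken at a real or a finite place.

At a complex place the symmetric space is hyperbolic $3$-space, whose quotients are not algebraic varieties. Nevertheless, Prasanna and Venkatesh \cite{PV21} predict that the periods of the harmonic $2$-form attached to a Bianchi newform are governed by a regulator on $K_1$. For a base change form, these periods can be expressed by a twisted adjoint $L$-value \cite{Hi99, TU22}, which is a regulator of modular units by the work of Beilinson \cite{Be85}. For other forms, Horawa and Prasanna \cite{HP23} related the prediction to the coherent cohomology of Siegel threefolds, using the transfer of Harris, Soudry and Taylor \cite{HST93}.

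These results concern closed surfaces, and only involve the cohomology class of the form. The Abel--Jacobi invariants, i.e.\ the integrals over surfaces bounded by geodesics, depend on the harmonic form itself. It is natural to ask whether they also come from algebraic geometry. We know of no description of them in the literature, even a conjectural one.

In this paper, we will answer this question for base change forms and the special cycles of Kudla and Millson \cite{KM90}. Let $f$ be a newform of weight two on $\Gamma_0(N)$. Let $k$ be an imaginary quadratic field with character $\chi$, in which all primes dividing $N$ split. Let $\Gamma \subset \SL_2(\mathcal{O}_k)$ be the group of matrices that are upper triangular modulo $N$, and $M$ the quotient of hyperbolic $3$-space by $\Gamma$. The base change of $f$ gives a cuspidal harmonic $2$-form $\omega_f$ on $M$, which we scale to have algebraic periods.

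An indefinite binary Hermitian form over $k$ defines a hyperbolic plane, and a pair of forms whose planes cross defines an oriented geodesic. Its image in $M$ is closed or joins two cusps. We sum these geodesics over the $\Gamma$-classes in a genus of pairs (see Section \ref{subsec:classical}), and call any $\Qbar$-linear combination of such sums a \textit{special cycle}.

On the algebraic side, consider the integrals
\begin{equation}
\label{eq:reg}
\int_{X(\Cb)} \log|\Psi| \, f_1 \wedge \overline{g_1}.
\end{equation}
Here $X$ is a modular curve over $\Qb$ of any level, not necessarily geometrically connected, and $\Psi \in \Qb(X)^\times$ has all its zeros and poles at CM points and cusps. The holomorphic differentials $f_1$ and $g_1$ are defined over $\Qbar$, and lie in the automorphic representations of $f$ and $f \otimes \chi$ respectively. Let $\Rc \subset \Cb$ be the $\Qbar$-span of these integrals, and $\Rc_0$ the span of those in which $\Psi$ is a modular unit. The following is a special case of Theorem \ref{thm:Main}.

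\begin{thm}
\label{thm:intro}
There is a nonzero number $R \in \Rc_0$, depending only on $f$ and $k$, such that every special cycle $Z$ on $M$ has the following properties.
\begin{enumerate}
\item There is a Hecke operator $t$ fixing $\omega_f$ such that the special cycle $tZ$ is a boundary.
\item If $Z = \partial \Sigma$ for a $2$-chain $\Sigma$ with algebraic coefficients, then
$$
\int_\Sigma \omega_f \in \frac{1}{R} \cdot \Rc .
$$
\end{enumerate}
\end{thm}

\begin{rmk}
The integral \eqref{eq:reg} is the value on $f_1 \boxtimes \overline{g_1}$ of Beilinson's regulator current for the function $\Psi$ on the diagonal of $X \times X$. This function defines a $K_1$-class on the complement of finitely many pairs of CM points and cusps. The elements of $\Rc$ are periods in the sense of Kontsevich and Zagier, so $\int_\Sigma \omega_f$ is a quotient of two periods.
\end{rmk}

\begin{rmk}
By part (1), every special cycle has an Abel--Jacobi invariant in $\Cb/\Qbar$, namely the integral of $\omega_f$ over a chain bounded by $tZ$. It is independent of $t$, since the Hecke operators we use commute. By part (2), it lies in $R^{-1}\Rc/\Qbar$.
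\end{rmk}

\begin{rmk}
Theorem \ref{thm:Main} allows every level and has a weaker hypothesis on $k$. Our method does not apply to Bianchi forms that do not come from $\Qb$, nor does it separate the geodesics within a genus. We make no claim about transcendence.
\end{rmk}

The proof starts with a regularized theta lift from weight $\frac12$ to the totally geodesic surfaces in $M$. This lift is locally constant, and its values are algebraic because mock theta functions have algebraic coefficients. It therefore defines a chain bounded by a special cycle. The integral of $\omega_f$ over this chain is a regularized integral of a Fourier--Jacobi coefficient of the theta lift of $\omega_f$ from $\SO(3,1)$ to $\Sp_4$. That Siegel form is also a theta lift from $\SO(2,2)$, and on this side the same regularized integral produces logarithms of Borcherds products. The comparison resembles the Katok--Sarnak formula of Duke, Imamo\=glu and T\'oth \cite{DIT16}, in which surface integrals and CM values of a Maass form are governed by one form of weight $\frac12$.

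The paper is organized as follows. Section \ref{sec:prelim} introduces the cycles and the regulators, and Section \ref{sec:lifts} the two regularized lifts. In Section \ref{sec:Sp4}, we compare the two theta lifts to $\Sp_4$. In Section \ref{sec:main}, we show that our chains account for all special cycles and prove the main theorem. The last section contains the proof of Theorem \ref{thm:intro} and an example.

\section{Special Cycles and Regulators.}
\label{sec:prelim}

We view $\Qbar$ inside $\Cb$. Schwartz spaces $\Sc(\cdot)$ over $\Af$ consist of $\Qbar$-valued functions, and we extend scalars when comparing them with complex representations. Let $\pi$ be the automorphic representation of $\PGL_2(\Ab)$ generated by $f$. From now on, $k$ is an imaginary quadratic field of discriminant $\Delta$, subject only to the following hypothesis.
\begin{enumerate}
\item[(H)] We have $\pi \not\cong \pi \otimes \chi$, and $\pi_p$ is a principal series for every prime $p$ that does not split in $k$.
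\end{enumerate}
Then the base change $\pi_k$ is a cuspidal representation of $\PGL_2(\Ab_k)$.

\subsection{Bianchi manifolds.}
Let $V$ be the space of Hermitian $2 \times 2$ matrices over $k$, with $Q(x) = -\det x$ and $(x,x) = 2Q(x)$. It has signature $(3,1)$ and discriminant character $\chi$. The group $\{g \in \GL_2(k) : \det g \in \Qb^\times\}$ acts on $V$ by $x \mapsto gxg^*/\det g$, and its quotient by $\mathbb{G}_m$ is $H := \SO(V)$. This gives a map from $H$ to $\PGL_2$ over $k$. Hyperbolic $3$-space is the set $\Dc$ of positive definite $z \in V(\Rb)$ with $(z,z) = -1$. For a neat, compact open subgroup $K \subset H(\Af)$, we set
$$
M_K := H(\Qb)_+ \backslash \Dc \times H(\Af)/K,
$$
where $+$ denotes the stabilizer of $\Dc$.

A \textit{chain} is a finite $\Qbar$-linear combination of geodesic triangles in $M_K$, whose vertices may be cusps. Boundaries are taken in the sense of currents on $M_K$. Thus a chain without boundary defines a Borel--Moore homology class.

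\subsection{Special cycles.}
For $x \in V$ with $Q(x) > 0$, the space $V_x := x^\perp$ has signature $(2,1)$. Let $H_x = \SO(V_x)$, and let $\Dc_x \subset \Dc$ be the plane $(x,z) = 0$, co-oriented by this function. If the matrix $Q(x,y)$ of $Q$ on a pair of vectors is positive definite, then $\Dc_{x,y} := \Dc_x \cap \Dc_y$ is an oriented geodesic. For $T > 0$ and $\varphi \in \Sc(V(\Af)^2)^K$, the sums
$$
\sum_{Q(x,y) = T} \varphi(h^{-1}x, h^{-1}y) \, \Dc_{x,y}, \qquad h \in H(\Af),
$$
descend to a cycle $Z(T,\varphi)$ on $M_K$. The \textit{special cycles} are the elements of the $\Qbar$-span $\Zc$ of all $Z(T, \varphi)$. For $a \in \GL_2(\Qb)$, we have
\begin{equation}
\label{eq:symmetry}
Z({}^ta T a, \varphi) = \sgn(\det a) \, Z(T, \varphi(\cdot\, a)).
\end{equation}

For $h \in H(\Af)$, let $K_x = H_x(\Af) \cap hKh^{-1}$. The surface of finite area
$$
Y = Y(x,h) := H_x(\Qb)_+ \backslash \Dc_x \times H_x(\Af)/K_x
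$$
maps to $M_K$ by $(z, h_0) \mapsto (z, h_0h)$. For $n > 0$ and $\varphi_0 \in \Sc(V_x(\Af))^{K_x}$, the vectors $y \in V_x$ with $Q(y) = n$ define a cycle $Z_Y(n, \varphi_0)$ on $Y$ in the same way. We use the same symbol for its image in $M_K$. If $Q(x) = m$ and $r \in \Qb$, then Witt's theorem gives, as in \cite{Ku97},
\begin{equation}
\label{eq:decomp}
Z\left( \begin{pmatrix} m & mr \\ mr & n + mr^2 \end{pmatrix}, \varphi \right) = \sum_{h} Z_{Y(x,h)}\big(n, \varphi(h^{-1}x, h^{-1}(rx + \cdot))\big).
\end{equation}
Here $h$ runs over $H_x(\Af) \backslash H(\Af)/K$, and only finitely many $h$ contribute.

The pairs $(x',y)$ with $Q(x') = m$ and $y \perp x'$ form a closed subset of $V(\Af)^2$, and $K$-orbits are open in the set of vectors of norm $m$. Hence we can choose $\varphi$ so that, for $r = 0$, a single prescribed pair $(Y, \varphi_0)$ occurs in \eqref{eq:decomp}. In particular, each $Z_Y(n, \varphi_0)$ is special.

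\subsection{Base change forms.}
The harmonic $2$-forms attached to $\pi_k$ pull back to the manifolds $M_K$. Let $\Hc$ be the $\Qbar$-space of those pull-backs whose integrals over all chains without boundary are algebraic. The $\pi_k$-part of the compactly supported cohomology is defined over $\Qbar$, so $\Hc$ is a $\Qbar$-structure on the space of all pull-backs. It is a semisimple $H(\Af)$-module.

An element $\gamma \in \GL_2(k)$ acts on $V$ by the similitude $x \mapsto \gamma x \gamma^*$, whose factor is positive. It also acts on the tower of the $M_K$, and preserves $\Hc$.

\begin{lemma}
\label{lemma:transitive}
The group $\GL_2(k)$ permutes the irreducible submodules of $\Hc$ transitively.
\end{lemma}

\begin{proof}
Let $\psi_k$ be a non-trivial character of $k \backslash \Ab_k$. Since the forms are cuspidal, each irreducible submodule has a nonzero Fourier coefficient with respect to $\psi_k(a\,\cdot)$ for some $a \in k^\times$. After applying a diagonal matrix, we may take $a = 1$. If two distinct submodules had this property, the projections onto them would give two independent Whittaker functionals on the finite part of $\pi_k$. This is impossible.
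\end{proof}

\subsection{Regulators.}
Let $X$ run through the modular curves over $\Qb$ attached to compact open subgroups of $\GL_2(\widehat{\Zb})$. We write $\int_X$ for the integral over $X(\Cb)$ divided by the degree of $X$ over the $j$-line. Let $\Omega_f$ and $\Omega_{f,\chi}$ be the spaces of holomorphic differentials over $\Qbar$, of all levels, that belong to $\pi$ and $\pi \otimes \chi$. We set
$$
\Omega := \Omega_f \otimes \overline{\Omega_{f,\chi}},
$$
and regard $f_1 \otimes \overline{g_1} \in \Omega$ as the $2$-form $f_1 \wedge \overline{g_1}$ when we integrate it over $X$. By (H), $\Omega$ has no nonzero linear functional invariant under the diagonal action of $\GL_2(\Af)$. In particular, $\int_X \alpha = 0$ for all $\alpha \in \Omega$.

The discriminant gives a section $\delta$ of $(\Omega^1_X)^{\otimes 6}$ over $\Qb$ without zeros or poles away from the cusps. Let $\|\cdot\|$ be a constant multiple of the Petersson metric.

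\begin{lemma}
\label{lemma:delta}
We have $\int_X \log\|\delta\| \, \alpha \in \Rc_0$ for all $\alpha \in \Omega$.
\end{lemma}

\begin{proof}
For $g \in \GL_2(\Af)$, the quotient $g\delta/\delta$ is a modular unit over $\Qb$. So the integral defines an invariant linear map $\Omega \to \Cb/\Rc_0$, which must vanish.
\end{proof}

\section{Two Regularized Theta Lifts.}
\label{sec:lifts}

Let $\tau = u + iv$ be in the upper half plane, $\ebf(a) = e^{2\pi i a}$ and $q = \ebf(\tau)$. We write $\int^{\reg}$ for the limit as $v_0 \to \infty$ of the integral, against $du\,dv/v^2$, over the part $v \le v_0$ of the usual fundamental domain of $\SL_2(\Zb)$.

We will use two theta kernels of weight $-\frac12$ attached to ternary quadratic spaces $U$. The group $\Mp_2(\Zb)$ acts on $\Sc(U(\Af))$ by the Weil representation, normalized so that the kernel depends equivariantly on the Schwartz function. Each function lies in a finite dimensional subrepresentation with finite image. An \textit{input} for $U$ is an $\Mp_2(\Zb)$-invariant finite sum
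$$
F = \sum_j F_j \otimes \varphi_j = \sum_{n \gg -\infty} c_F(n) q^n, \qquad \varphi_j, c_F(n) \in \Sc(U(\Af)),
$$
where the $F_j$ are weakly holomorphic forms of weight $\frac12$ on congruence subgroups with algebraic Fourier coefficients. We call $F$ \textit{holomorphic} if $c_F(n) = 0$ for $n < 0$.

\subsection{A locally constant lift.}
For $(z,h_0)$ on the surface $Y = Y(x,h)$ and $\varphi_0 \in \Sc(V_x(\Af))^{K_x}$, define
$$
\theta(\tau, z, h_0; \varphi_0) := v^{3/2} \sum_{y \in V_x} \varphi_0(h_0^{-1}y) \, (y,z) \, e^{-2\pi v (y,z)^2} q^{Q(y)}.
$$
For a $K_x$-invariant input $F$ and $\omega \in \Hc^K$, we set
$$
\Phi(F) := \sqrt{2} \int^{\reg} \sum_j F_j \, \theta(\varphi_j), \qquad J(\varphi_0, \omega) := \int_Y \theta(\varphi_0) \, \omega.
$$
The first is a function on $Y$, and the second is a function of $\tau$. Lifts of this kind were studied in \cite{Bo98, BF04, Hov12}. We include a proof of the properties we need.

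\begin{prop}
\label{prop:chain}
The function $\Phi(F)$ is locally constant outside a finite union of geodesics, and its values there are algebraic. The chain $\Sigma_F := \Phi(F) \cdot [Y]$ satisfies
\begin{equation}
\label{eq:chain}
\partial \Sigma_F = \pm 2 \sum_{n > 0} Z_Y(n, c_F(-n)), \qquad
\int_{\Sigma_F} \omega = \sqrt{2} \int^{\reg} \sum_j F_j \, J(\varphi_j, \omega).
\end{equation}
\end{prop}

\begin{proof}
On the region $v \ge 1$, we integrate first over $u$ and obtain
\begin{equation}
\label{eq:erfc}
\Phi(F) = \Phi_1 + \sum_{y \in V_x} c_F(-Q(y))(h_0^{-1}y) \, \sgn((y,z)) \erfc\big(\sqrt{2\pi}\,|(y,z)|\big).
\end{equation}
Here $\Phi_1$ comes from $v \le 1$, and is smooth of moderate growth. In the sum, $Q(y)$ is bounded above, $(y,z)^2 \ge -2Q(y)$, and $c_F(n) = O(e^{C\sqrt{n}})$. So the sum and its truncations at $v_0$ are dominated by a theta series of the majorant at $z$, which has moderate growth. Since $\omega$ decays rapidly, we may interchange the two integrals. This gives the second formula in \eqref{eq:chain}.

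The terms with $Q(y) \le 0$ are smooth, and a term with $Q(y) > 0$ jumps by twice its coefficient across $\Dc_{x,y}$. Let $L = -2iv^2 \partial/\partial\overline{\tau}$. The Kudla--Millson kernel
$$
\theta^{\mathrm{KM}}(\varphi_0) := v^{1/2} \sum_{y \in V_x} \varphi_0(h_0^{-1}y) \, e^{-2\pi v (y,z)^2} q^{Q(y)} \, d(y,z)
$$
has weight $\frac32$, and direct differentiation shows that $d\theta = 2L\theta^{\mathrm{KM}}$. By Stokes' theorem,
$$
d\Phi(F) = 2\sqrt{2} \lim_{v \to \infty} \int_0^1 \sum_j F_j \, \theta^{\mathrm{KM}}(\varphi_j) \, du,
$$
which vanishes away from the geodesics above. These have finitely many images in $Y$, and cut it into finitely many regions. Hence $\Sigma_F$ has the stated boundary.

It remains to evaluate $\Phi(F)$ on one region. Choose in it a point $z$ that spans a rational line. At this point, $\theta(\varphi_j)$ is a sum of products $\theta_P \cdot v^{3/2} \overline{\vartheta}$, where $\theta_P$ is a binary theta series of weight one and $\vartheta$ is a unary theta series of weight $\frac32$. Both have algebraic coefficients. There is a harmonic Maass form $\tilde{\vartheta}$ of weight $\frac12$ with $L\tilde{\vartheta} = v^{3/2}\overline{\vartheta}$, whose holomorphic part has algebraic coefficients at every cusp. This follows from \cite[Section 3.3]{CL20} after rescaling $\tau$ (see also \cite{Zw02, BS17}).

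Thus $\sum_j F_j\theta(\varphi_j) = LE$, where $E$ is a sum of products $F_j \theta_P \tilde{\vartheta}$. After averaging, we may assume that $E$ has weight two on $\SL_2(\Zb)$. By Stokes' theorem again, $\Phi(F)$ is $\sqrt{2}$ times the limit of the constant term of $E$. The non-holomorphic parts contribute zero to this limit, and the holomorphic parts contribute an algebraic number.
\end{proof}

We will need one closed chain of this type with a nonzero period.

\begin{lemma}
\label{lemma:closed}
For some level $K$, there are a surface $Y$, a holomorphic input $F$ and a form $\omega \in \Hc^K$ such that $\int_{\Sigma_F} \omega \ne 0$.
\end{lemma}

\begin{proof}
Since $|\Delta|$ is a norm from $k$, we may apply an element of $\GL_2(k)$ and replace $Q$ by $Q/|\Delta|$. Choose $x$ so that $V_x$ consists of the rational symmetric matrices. We view these as binary quadratic forms $y = [a,b,c]$. Then $Q(y) = (b^2 - 4ac)/(4|\Delta|)$ and $H_x = \PGL_2$.

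For $r \in \Zb$, let $\varphi_r(y)$ be the genus character $\chi_\Delta(y)$ if $y$ is integral and $b^2 - 4ac \equiv \Delta r^2 \bmod 4\Delta$, and zero otherwise. The twisting map of \cite[Section 3]{AE13}, applied to Jacobi's theta function, shows that $F = \sum_{r \in \Zb} \varphi_r q^{r^2/4}$ is an input. It transforms under $\GL_2(\widehat{\Zb})$ by $\chi \circ \det$. By Proposition \ref{prop:chain}, we get $\Phi(F) = C \chi(\det h_0)$ for a constant $C$.

To find $C$, we identify $z$ with a point $w$ of the upper half plane. Then $(y,z)$ is a constant multiple of $(a|w|^2 + b\,\mathrm{Re}\,w + c)/\mathrm{Im}\,w$. Let $\mathrm{Im}\,w \to \infty$ in \eqref{eq:erfc}. The terms with $a \ne 0$ tend to zero, both in $\Phi_1$ and in the sum. For $a = 0$, the genus character is $\chi(c)$, so Poisson summation in $c$ gives $\Phi_1 \to 0$. In the sum we have $Q(y) \le 0$, so $a = 0$ forces $b = 0$. Therefore
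$$
C = \pm 2 \lim_{\epsilon \to 0^+} \sum_{c \ge 1} \chi(c) \erfc(\epsilon c) = \pm 2 L(0,\chi) \ne 0.
$$

Finally, the Asai $L$-function of $\pi_k$ twisted by $\chi$ is $L(s, \Ad\pi \otimes \chi)\zeta(s)$, which has a pole at $s = 1$. Its integral representation then shows that $\int_Y \chi(\det h_0) \, \omega \ne 0$ for some $\omega \in \Hc$. See \cite{Fl88}, and \cite{Hi99} or \cite[Section 6]{BSV16} for the cohomological vector, whose archimedean factor is the Mellin transform of a $K$-Bessel function.
\end{proof}

\subsection{The Borcherds lift.}
For $m \in \Qb_{>0}$, let $U_m$ be the space of traceless matrices in $M_2(\Qb)$ with the quadratic form $Q = m \cdot \det$. It has signature $(1,2)$, and its Shimura varieties are the modular curves. At a point $(w,g)$ of $X$, the Siegel theta kernel is
$$
\theta'(\tau, w, g; \varphi_0) := v \sum_{y \in U_m} \varphi_0(g^{-1}y) \, \ebf\big(Q(y_+)\tau + Q(y_-)\overline{\tau}\big),
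$$
where $y = y_+ + y_-$ is the decomposition defined by $w$. For $\alpha \in \Omega$, we set
$$
J'(\varphi_0, \alpha) := \int_X \theta'(\varphi_0) \, \alpha .
$$

\begin{prop}
\label{prop:Borcherds}
For every input $F$ for $U_m$ and every $\alpha \in \Omega$, we have
$$
\int^{\reg} \sum_j F_j \, J'(\varphi_j, \alpha) \in \Rc.
$$
If $F$ is holomorphic, then this number lies in $\Rc_0$.
\end{prop}

\begin{proof}
Let $\Phi'(F)$ be Borcherds' regularized lift \cite{Bo98}. It is the limit of the truncated integrals of $\sum_j F_j \theta'(\varphi_j)$, after subtracting $c_F(0)(0) \log v_0$. This term integrates to zero against $\alpha$. The remaining terms are bounded as in \eqref{eq:erfc}, by a function of moderate growth with logarithmic singularities at finitely many points. So the number in question equals $\int_X \Phi'(F) \, \alpha$.

By McGraw's theorem \cite{Mc03}, $F$ is a $\Qbar$-linear combination of inputs with integral coefficients, which can be taken holomorphic if $F$ is. We may therefore assume that the coefficients of $F$ are sufficiently divisible integers. Then \cite[Theorem A]{HM20} gives $\Phi'(F) = -4\log\|s\|$, where $s$ is a rational section over $\Qb$ of a power $(\Omega_X^1)^{\otimes e}$. Away from the cusps, its divisor is the combination of CM points prescribed by the principal part of $F$. The function $\Psi = s^6/\delta^e$ lies in $\Qb(X)^\times$, and is a modular unit if $F$ is holomorphic. Since $6\log\|s\| = \log|\Psi| + e\log\|\delta\|$, the claim follows from Lemma \ref{lemma:delta}.
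\end{proof}

\section{Theta Lifts from $\SO(3,1)$ and $\SO(2,2)$ to $\Sp_4$.}
\label{sec:Sp4}

Let $\Jc$ be the $\Qbar$-span of the functions $J(\varphi_0, \omega)$, over all levels and surfaces. Let $\Jc'$ be the $\Qbar$-span of the functions $J'(\varphi_0, \alpha)$, over all $m$. The goal of this section is the following comparison.

\begin{thm}
\label{thm:transfer}
There is a constant $c \in \Cb^\times$ such that $\Jc \subset c \cdot \Jc'$.
\end{thm}

\subsection{Results on the theta correspondence.}
Let $U$ be a quaternary quadratic space with discriminant character $\chi_U$. By the \textit{parameter} of an automorphic representation, we mean its Satake parameters at almost all primes, in the standard representation of the dual group. We will use the following results.

\begin{enumerate}
\item[(T1)] (Howe duality \cite{GT16}.) Let $\sigma$ be an irreducible representation of $\Or(U)(\Qb_p)$. The maximal semisimple $\Sp_4(\Qb_p)$-quotient of the coinvariants of $\Sc(U(\Qb_p)^2) \otimes \sigma$ is irreducible or zero.

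\item[(T2)] (Conservation relations \cite{SZ15}.) Let $n(\sigma)$ be the least $n$ such that $\sigma$ occurs in the correspondence with $\Sp_{2n}(\Qb_p)$. Then $n(\sigma) + n(\sigma \otimes \det) = 4$. No irreducible representation of $\Sp_4(\Qb_p)$ occurs for both the split and the anisotropic quaternary space.

\item[(T3)] (Rallis \cite{Ra82, Ra84}.) At a good prime, there is a homomorphism from the spherical Hecke algebra of $\Sp_4$ to that of $\Or(U)$ that matches their actions on the unramified Schwartz function. It sends a parameter $\rho$ of $\Or(U)$ to $\chi_U \otimes (\rho \oplus 1)$. If $\rho$ corresponds to a parameter $\rho_1$ of $\SL_2$, then $\rho = (\chi_U \otimes \rho_1) \oplus 1$. In every Witt tower, the first nonzero theta lift of a cuspidal representation is cuspidal.

\item[(T4)] (\cite{KRS92}, \cite[Theorem 7.2.5]{KR94}, \cite{Mo97}.) Let $\Pi$ be an irreducible cuspidal representation of $\Sp_4(\Ab)$ whose partial standard $L$-function has a pole at $s = 1$. Then $\Pi$ has a nonzero theta lift to $\Or(U)$ for some quaternary $U$ with $\chi_U = 1$. If this lift is cuspidal, then its lift back to $\Sp_4$ is the space $\Pi$ itself.
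\end{enumerate}

We also recall that $L(s, \Ad\pi' \otimes \chi)$ does not vanish at $s = 1$ for any cuspidal representation $\pi'$ of $\GL_2(\Ab)$ \cite{Sh81}.

The forms in $\Hc$ have parameter $\Ad\pi \oplus \chi$. Let $V' = (M_2(\Qb), \det)$, on which $\GL_2 \times \GL_2$ acts by $x \mapsto g_1xg_2^{-1}$. The restrictions to $\SO(V')(\Ab)$ of the forms in $\pi \boxtimes (\pi \otimes \chi)$ have parameter $(\Ad\pi \otimes \chi) \oplus \chi$. Neither of the two $L$-functions has a pole at $s = 1$. By (T3), the lifts to $\SL_2$ vanish in both cases. The lifts to $\Sp_4$ are therefore cuspidal, and they have the same tempered parameter
\begin{equation}
\label{eq:parameter}
(\Ad\pi \otimes \chi) \oplus \chi \oplus 1 .
\end{equation}

\subsection{The lift from $\SO(2,2)$.}
Let $\Theta'$ be the space of all theta lifts of $\pi \boxtimes (\pi \otimes \chi)$ from $\SO(V')$ to $\Sp_4$.

\begin{prop}
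\label{prop:KR}
Let $\Pi$ be an irreducible cuspidal representation of $\Sp_4(\Ab)$ with parameter \eqref{eq:parameter}. If $\Pi_p$ is a quotient of $\Sc(V(\Qb_p)^2)$ for every prime $p$, then $\Pi \subset \Theta'$.
\end{prop}

\begin{proof}
The standard $L$-function of $\Pi$ has a pole at $s = 1$. By (T4), $\Pi$ has a nonzero lift to a space $U$ that is similar to the norm form of a quaternion algebra $B$. The parameter is tempered, so $\Pi$ does not occur in a smaller dimension, and the lift is cuspidal. Hence $\Pi$ consists of theta lifts of cusp forms on $\SO(U)$ with parameter $(\Ad\pi \otimes \chi) \oplus \chi$.

These forms are sums of restrictions of cusp forms on $\GSO(U) = (B^\times \times B^\times)/\mathbb{G}_m$ (see \cite[Chapter 4]{HS12}). Let $\pi_1 \boxtimes \pi_2^\vee$ be a representation that contributes. By temperedness, each $\pi_i$ transfers to a cuspidal representation of $\GL_2(\Ab)$, for which we use the same letter. Since $L(s, \pi_1 \times \pi_2^\vee \otimes \chi)$ has a pole at $s=1$, we have $\pi_2 \cong \pi_1 \otimes \chi$. It follows that $\Ad\pi_1 \cong \Ad\pi$, so $\pi_1$ is a twist of $\pi$ by \cite[Theorem 4.1.2]{Ram00}. Twisting both $\pi_i$ by the same character does not change the restriction to $\SO(U)$, and we may take $\pi_1 = \pi$.

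Suppose that $B$ ramifies at a prime $p$. Then $\pi_p$ is a discrete series, so $p$ splits in $k$ by (H), and $V(\Qb_p)$ is split. But $\Pi_p$ also occurs for the anisotropic space $U(\Qb_p)$, which contradicts (T2). Thus $B$ is split at all primes, and $U \cong V'$.
\end{proof}

The space $V'(\Rb)$ is the sum of the positive plane spanned by $\SO(2)$ and its orthogonal complement. Let $x_1, x_2$ be orthonormal coordinates on the former, and $|\cdot|$ the associated Euclidean norm. We regard $\Omega$ as a space of forms of weight $(2,-2)$ in $\pi \boxtimes (\pi \otimes \chi)$, and set
$$
\phi'(x,y) := (x_1 \pm i x_2)^2 \, e^{-\pi|x|^2 - \pi|y|^2},
$$
with the sign that pairs with this weight. Let $\Ac' \subset \Theta'$ be the $\Qbar$-span of the lifts of all $\alpha \in \Omega$ by the Schwartz functions $\phi' \otimes \varphi'$, with $\varphi' \in \Sc(V'(\Af)^2)$. It is stable under $\Sp_4(\Af)$.

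\begin{lemma}
\label{lemma:Ktype}
The space $\Theta'$ contains no vector of $\mathrm{U}(2)$-type $\det^2$. Every highest weight vector of weight $(2,0)$ in $\Theta'$ lies in $\Cb\Ac'$.
\end{lemma}

\begin{proof}
The Fock model consists of the polynomials in variables $z_{ai}, w_{aj}$ with $a,i,j \in \{1,2\}$. The group $\mathrm{U}(2)$ acts on the index $a$, by the standard representation on $z$ and by its dual on $w$. The non-compact part of $\mathfrak{so}(2,2)$ acts by multiplication by the invariants $r_{ij} = \sum_a z_{ai}w_{aj}$, up to nonzero constants and terms that lower the degree.By \cite[Section 3]{Ho89}, the highest weight vectors of weight $(2,2)$ are generated over $\Cb[r_{ij}]$ by $\det(z)^2$, and those of weight $(2,0)$ by the products $z_{1i}z_{1i'}$. By induction on the degree, the same polynomials generate them under the enveloping algebra of $\mathfrak{so}(2,2)$. In a theta integral we can move this algebra onto the cusp form. So it suffices to consider these generators.

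Under $\SO(2) \times \SO(2) \subset \GL_2(\Rb)^2$, the first generator has weight $(0,0)$, and the others span the weights $(0,0)$ and $\pm(2,-2)$. The weight $(0,0)$ does not occur in $\pi \boxtimes (\pi \otimes \chi)$. The other two are exchanged by the element $(\mathrm{diag}(1,-1), \mathrm{diag}(1,-1))$ of $\SO(V')(\Rb)$, and the forms of weight $(2,-2)$ are those in $\Cb\Omega$.
\end{proof}

\begin{lemma}
\label{lemma:multone}
The $\Sp_4(\Af)$-module $\Cb\Ac'$ is admissible and multiplicity free, and its irreducible summands have models over $\Qbar$.
\end{lemma}

\begin{proof}
The lifts extend to cusp forms on $\GSp_4(\Ab)$ as in \cite{HK92}. These span a semisimple $\GSp_4(\Af)$-module, which is a quotient of the $\SO(V')(\Af)$-coinvariants of $\Sc(V'(\Af)^2) \otimes \Omega$. The local theta lift of an irreducible representation of $\GSO(2,2)$ to $\GSp_4$ is irreducible \cite[Theorem 8.2]{GT11}. So the coinvariants have an irreducible maximal semisimple quotient. The kernel of the quotient map is unique, hence stable under $\mathrm{Aut}(\Cb/\Qbar)$, and the quotient is defined over $\Qbar$. Its restriction to $\Sp_4(\Af)$ is admissible, and is multiplicity free by \cite{AP06}. The module $\Cb\Ac'$ is a quotient of this restriction.
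\end{proof}

\subsection{The lift from $\SO(3,1)$.}
For $z \in \Dc$, let $|x|_z^2 = (x,x) + 2(x,z)^2$. Consider the Schwartz function with values in $1$-forms on $\Dc$
$$
\phi(x,y) := (y,z) \, e^{-\pi|x|_z^2 - \pi|y|_z^2} \, d(x,z).
$$
In the Fock model it is a product $z_{1i}w_{21}$, with $i \le 3$, and $\mathrm{U}(2)$ acts with an extra twist by $\det$. So $\phi$ is a highest weight vector of weight $(2,0)$.

Fix an irreducible submodule $\Hc_1 \subset \Hc$. For $\omega \in \Hc_1$ and $\varphi \in \Sc(V(\Af)^2)$, let $\Theta(\varphi,\omega)$ be the integral over $M_K$ of the wedge product of $\omega$ with the theta kernel of $\phi \otimes \varphi$. We divide by the index of $K$ relative to a fixed level. Let $\Ac$ be the $\Qbar$-span of these cusp forms on $\Sp_4(\Ab)$.

\begin{prop}
\label{prop:rational}
We have $\Ac \subset c_1\Ac'$ for some $c_1 \in \Cb^\times$.
\end{prop}

\begin{proof}
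We may assume that $\Ac \ne 0$. First we show that $\Cb\Ac$ is irreducible. Let $\sigma_p$ be a local component of $\Hc_1$. It is a summand of the restriction of $\pi_{k,p}$. Now $\pi_{k,p}$ has a nonzero $\PGL_2(\Qb_p)$-invariant functional. This is clear if $p$ splits. Otherwise $\pi_{k,p}$ is induced from $(\mu \circ \mathrm{Nm}, \mu^{-1} \circ \mathrm{Nm})$ by (H), and such representations are distinguished \cite{Ha91}.

The summands of the restriction are conjugate under $\GL_2(k \otimes \Qb_p)$. So $\sigma_p$ has an invariant functional for the stabilizer of some anisotropic vector. Restricting Schwartz functions to the orbit of this vector, we see that a constituent of the induction of $\sigma_p$ to $\Or(V)(\Qb_p)$ occurs for $\SL_2$. This induction is irreducible or of the form $\sigma \oplus (\sigma \otimes \det)$. By (T2), only one constituent occurs for $\Sp_4$.

By (T1), the $H(\Af)$-coinvariants of $\Sc(V(\Af)^2) \otimes \Hc_1$ therefore have an irreducible maximal semisimple quotient, which must be $\Cb\Ac$. As in Lemma \ref{lemma:multone}, the kernel is defined over $\Qbar$. Hence $\Ac$ is a $\Qbar$-structure on $\Cb\Ac$.

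Every irreducible summand of the cuspidal representation generated by $\Ac$ satisfies the hypotheses of Proposition \ref{prop:KR}. By Lemma \ref{lemma:Ktype}, we get $\Cb\Ac \subset \Cb\Ac'$. By Lemma \ref{lemma:multone} and the density theorem, the projection onto $\Cb\Ac$ is given at each level by a Hecke operator with algebraic coefficients. It preserves $\Ac'$, so there is a nonzero element $a \in \Ac' \cap \Cb\Ac$.

Write $a = \sum_i b_i a_i$ with $b_i \in \Cb^\times$ and linearly independent $a_i \in \Ac$. By the density theorem again, some Hecke operator with algebraic coefficients fixes $a_1$ and kills the other $a_i$. Then $b_1a_1 \in \Ac'$. Since $a_1$ generates $\Ac$, we obtain $b_1\Ac \subset \Ac'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:transfer}.}
Let $g_\tau \in \SL_2(\Rb)$ be the upper triangular matrix with positive diagonal that sends $i$ to $\tau$. We embed $\SL_2 \times \SL_2$ in $\Sp_4$, and write $n(b)$ for the unipotent element of the Siegel parabolic attached to a symmetric matrix $b$. Let $\psi$ be the standard character of $\Qb \backslash \Ab$. For a form $\Xi$ on $\Sp_4(\Ab)$ and $m \in \Qb_{>0}$, define
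$$
P_m\Xi(\tau) := \lim_{t \to \infty} \frac{e^{2\pi m t}}{t} \int_{(\Qb \backslash \Ab)^2} \Xi\left( n\begin{pmatrix} b_1 & b_2 \\ b_2 & 0 \end{pmatrix} (g_{it}, g_\tau) \right) \psi(-mb_1) \, db_1 db_2
$$
whenever the limit exists. On a theta lift, the integral selects the pairs $(x,y)$ with $Q(x) = m$ and $y \perp x$.

Take $\Xi = \Theta(\varphi,\omega)$ and unfold the sum over $x$. We get finitely many integrals over quotients of $\Dc$ by stabilizers of vectors $x$. With $s = (x,z)$, the integrands are
$$
\sqrt{t} \, e^{-2\pi t s^2} ds \wedge \theta(\varphi_0) \, \omega,
$$
where $\theta$ is extended off $\Dc_x$ by the same formula. The series $\theta(\varphi_0)$ is dominated by a function of moderate growth on $M_K$, so $\theta(\varphi_0)\omega$ is bounded. The surfaces have finite area, and the Gaussian concentrates on them. By dominated convergence, $P_m\Xi$ is a nonzero algebraic multiple of
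$$
\sum_{h \in H_x(\Af) \backslash H(\Af)/K} \int_{Y(x,h)} \theta\big(\varphi(h^{-1}x, h^{-1}\,\cdot)\big) \, \omega .
$$
By the remark after \eqref{eq:decomp}, every $J(\varphi_0,\omega)$ with $\omega \in \Hc_1$ lies in $P_m\Ac$ for some $m$.

For $\Xi \in \Ac'$, the same unfolding applies on the product of two upper half planes. The vector $x \in V'$ has determinant $m$, and the Gaussian concentrates on the graph $w_1 = xw_2$, which has real codimension two. Its integral in the normal directions is asymptotic to a constant times $(mt)^{-1}$. The polynomial in $\phi'$ contributes a constant times $mt$, so the limit exists again.

The stabilizer of $x$ is $\{(xgx^{-1}, g)\} \cong \PGL_2$, and $x^\perp = x \cdot U_1$ is isometric to $U_m$. On the graph, the sum over $y$ is $\theta'$, and the translates of $\alpha$ restrict to $2$-forms in $\Omega$. It follows that $P_m\Ac' \subset c_2\Jc'$ for a constant $c_2 \ne 0$ independent of $m$. By Proposition \ref{prop:rational}, we have $J(\varphi_0,\omega) \in c\Jc'$ for all $\omega \in \Hc_1$, with $c = c_1c_2$.

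Finally, applying $\gamma \in \GL_2(k)$ to the data $(Y, \varphi_0, \omega)$ changes $J(\tau)$ into an algebraic multiple of $J(\lambda\tau)$ for some $\lambda \in \Qb_{>0}$. The space $\Jc'$ is stable under $\tau \mapsto \lambda\tau$, since it involves all the spaces $U_m$. The theorem now follows from Lemma \ref{lemma:transitive}. \qed

\section{Abel--Jacobi Invariants of Special Cycles.}
\label{sec:main}

By a \textit{Hecke operator} on $M_K$, we will mean an element of the spherical Hecke algebra of $\Or(V)$ at the good primes, with coefficients in $\Qbar$. These operators are their own transposes, and act on chains, on $\Zc$ and on $\Hc^K$. We can now state the main result.

\begin{thm}
\label{thm:Main}
Assume \textup{(H)}. There is a nonzero $R \in \Rc_0$ such that the following holds for every level $K$ and every special cycle $Z$ on $M_K$.
\begin{enumerate}
\item There is a Hecke operator $t$ acting as the identity on $\Hc^K$ such that $tZ$ is a boundary.
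\item If $Z = \partial\Sigma$ for a chain $\Sigma$, then $R\int_\Sigma \omega \in \Rc$ for all $\omega \in \Hc^K$.
\end{enumerate}
\end{thm}

\subsection{The chains $\Sigma_F$.}
We first prove part (2) for the chains of Section \ref{sec:lifts}.

\begin{prop}
\label{prop:flux}
There is a nonzero $R \in \Rc_0$ such that $R\int_{\Sigma_F} \omega \in \Rc$ for all surfaces $Y$, inputs $F$ and forms $\omega \in \Hc^K$.
\end{prop}

\begin{proof}
Write $F = \sum_j F_j \otimes \varphi_j$, with the $\varphi_j$ in a finite dimensional subrepresentation $S_0$ of $\Sc(V_x(\Af))^{K_x}$. By Theorem \ref{thm:transfer}, $\varphi_0 \mapsto c^{-1}J(\varphi_0,\omega)$ is an $\Mp_2(\Zb)$-equivariant map $S_0 \to \Jc'$. The map
$$
J' : \bigoplus_m \Sc(U_m(\Af)) \otimes \Omega \to \Jc'
$$
is equivariant and surjective, and its source is a union of representations with finite image. So there is an equivariant map $\iota$ from $S_0$ to this source with $J(\varphi_0,\omega) = c\,J'(\iota\varphi_0)$.

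The sum $\sum_j F_j \otimes \iota\varphi_j$ is invariant. Expanding it in a basis of $\Omega$, we write it as a finite sum $\sum_a F'_a \otimes \alpha_a$, where each $F'_a$ is an input for some $U_m$. If $F$ is holomorphic, then so are the $F'_a$. By \eqref{eq:chain} and Proposition \ref{prop:Borcherds}, the integral $\int_{\Sigma_F} \omega$ lies in $c\Rc$, and it lies in $c\Rc_0$ if $F$ is holomorphic.

For the data of Lemma \ref{lemma:closed}, the chain $\Sigma_F$ has no boundary, so the integral is a nonzero algebraic number. Therefore $R := c^{-1}$ lies in $\Rc_0$.
\end{proof}

\subsection{Bounding the special cycles.}
Fix $K$, and let $\Zc_0 \subset \Zc$ be the span of the boundaries of all the chains $\Sigma_F$. The first step of the next proof follows Zhang's approach to Kudla's modularity conjecture \cite{Zh09}.

\begin{prop}
\label{prop:bound}
For every $Z \in \Zc$, there is a Hecke operator $t$ acting as the identity on $\Hc^K$ such that $tZ \in \Zc_0$.
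\end{prop}

\begin{proof}
For a $\Qbar$-linear map $\ell : \Zc/\Zc_0 \to \Cb$ and $\varphi \in \Sc(V(\Af)^2)^K$, consider the formal series
$$
A_\ell(\varphi) := \sum_{T > 0} \ell(Z(T,\varphi)) \, q^T .
$$
We claim that it is a holomorphic Siegel cusp form of weight two.

Fix a surface $Y$. The series $\varphi_0 \mapsto \sum_{n > 0} \ell(Z_Y(n,\varphi_0))q^n$ is odd in $\varphi_0$, as weight $\frac32$ requires in signature $(2,1)$. By \eqref{eq:chain}, its product with any input has constant term zero. Borcherds' criterion \cite[Theorem 3.1]{Bo99} then shows that it is a modular form of weight $\frac32$ for the Weil representation. By \eqref{eq:decomp}, each Fourier--Jacobi coefficient of $A_\ell$ of positive index is a sum of products of these forms with unary Jacobi theta functions. So it is a Jacobi form of weight two. The coefficient of index zero vanishes, and \eqref{eq:symmetry} gives the symmetry under $\GL_2(\Zb)$.

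A symmetric formal Fourier--Jacobi series of genus two, with values in a representation of congruence type, is a Siegel modular form \cite{Br15, BR15}. We apply this to the finite dimensional $\Sp_4(\Zb)$-stable subspaces of $\Sc(V(\Af)^2)^K$. The resulting forms are cuspidal because all singular coefficients vanish, which proves the claim.

The map $A_\ell$ is equivariant under $\Sp_4(\Zb)$. By \eqref{eq:symmetry} and the support condition in the definition of $Z(T, \varphi)$, it is also equivariant under the rational Siegel parabolic. These groups generate $\Sp_4(\Qb)$, so $A_\ell$ defines an $\Sp_4(\Af)$-equivariant map to adelic cusp forms. Let $\mathcal{N}$ be the sum of the images of all the $A_\ell$. It is semisimple, and each local component of an irreducible summand is a quotient of $\Sc(V(\Qb_p)^2)$. All its vectors have $\mathrm{U}(2)$-type $\det^2$. By Proposition \ref{prop:KR} and Lemma \ref{lemma:Ktype}, the parameter \eqref{eq:parameter} does not occur in $\mathcal{N}$.

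Now write $Z = \sum_i Z(T_i, \varphi_i)$. As $\ell$ varies, the forms $A_\ell(\varphi_i)$ stay in the finite dimensional subspace of $\mathcal{N}$ of a fixed level. Its Hecke eigenvalues are algebraic. So there is an operator $t_1$ in the spherical Hecke algebra of $\Sp_4$ over $\Qbar$, at primes good for all the data, that kills this subspace and takes the value $1$ on \eqref{eq:parameter}. Let $t$ be its image under the homomorphism in (T3). Then $t$ is the identity on $\Hc^K$, and $A_\ell(t\varphi_i) = t_1A_\ell(\varphi_i) = 0$ for all $\ell$. Hence $tZ = \sum_i Z(T_i, t\varphi_i)$ lies in $\Zc_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}.}
Take $R$ from Proposition \ref{prop:flux} and $t$ from Proposition \ref{prop:bound}. Then $tZ = \partial\Sigma'$, where $\Sigma'$ is a linear combination of chains $\Sigma_F$. This proves (1).

If $Z = \partial\Sigma$, then $t\Sigma - \Sigma'$ has no boundary. Therefore
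$$
\int_\Sigma \omega = \int_{t\Sigma} \omega \in \int_{\Sigma'} \omega + \Qbar .
$$
We have $R\int_{\Sigma'}\omega \in \Rc$ by Proposition \ref{prop:flux}, and $R \cdot \Qbar \subset \Rc_0$. This proves (2). \qed

\section{The Classical Setting and an Example.}

\subsection{Proof of Theorem \ref{thm:intro}.}
\label{subsec:classical}
Suppose that all primes dividing $N$ split in $k$. Then $\pi_p$ is unramified at every non-split prime. In particular it is unramified at the primes dividing $\Delta$, so $\pi \not\cong \pi \otimes \chi$. Thus (H) holds.

Let $K_0 \subset H(\Af)$ be the image of the group of matrices in $\GL_2(\widehat{\mathcal{O}}_k)$ that are upper triangular modulo $N$ and have determinant in $\widehat{\Zb}^\times$. By strong approximation, the orbifold $M_{K_0}$ is $M = \Gamma \backslash \Dc$. A \textit{genus} is the set of rational pairs $(x,y)$ in one $K_0$-orbit on $V(\Af)^2$. These orbits are open in the set of pairs with $Q(x,y) = T$. So the sum of the geodesics $\Dc_{x,y}$ over the $\Gamma$-classes in a genus is a cycle $Z(T,\varphi)$.

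Choose a neat normal subgroup $K \subset K_0$ of finite index. Pulling back to $M_K$ preserves special cycles and boundaries, commutes with the Hecke operators at good primes, and multiplies integrals by the degree. Theorem \ref{thm:intro} therefore follows from Theorem \ref{thm:Main}. \qed

\subsection{Example.}
Take $f = \eta(\tau)^2\eta(11\tau)^2$ and $k = \Qb(\sqrt{-2})$, in which $11$ splits. Let $\beta \in k$ have order $e$ in $k/\mathcal{O}_k$, and choose a pair $(x,y)$ such that $\Dc_{x,y}$ is the geodesic $\{\beta,\infty\}$ from $\beta$ to $\infty$. The stabilizer of this pair is the split torus of matrices
$$
\begin{pmatrix} a & (1-a)\beta \\ 0 & 1 \end{pmatrix}.
$$
The classes in its genus are obtained by letting $a$ run through $\widehat{\Zb}^\times$, and the corresponding special cycle is the sum of modular symbols
$$
Z_\beta = \sum_{a \in (\Zb/e\Zb)^\times} \{a\beta, \infty\}.
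$$
Part (1) of Theorem \ref{thm:intro} says that the harmonic $1$-form $*\omega_f$ has integral zero over $Z_\beta$. This agrees with the vanishing of the central values $L(f/k, \xi, 1)$ for ring class characters $\xi$, which is forced by the sign of the functional equation. Part (2) describes the next invariant of these cycles. If a combination of the $Z_\beta$ bounds a sum of ideal triangles, then the integral of $\omega_f$ over these triangles is a quotient of regulator integrals formed with $f$ and $f \otimes \chi$.

\end{document}
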